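# Counting bound states with annuli: the semiclassical and Weyl classes in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the potentials $V\ge0$ on $\mathbb R^2$ for which the number of negative eigenvalues of $-\Delta-\alpha V$ is $O(\alpha)$, and those for which it obeys Weyl's law. Both criteria involve only integrals of $V$ over disjoint round annuli. They follow from a two-sided eigenvalue estimate valid for every measure, every dimension $d$ and every order $2s\le d$. We also obtain the optimal Cwikel–Lieb–Rozenblum inequality in the plane, up to a constant, and a criterion for the Cwikel–Solomyak operator to lie in any Schatten–Lorentz ideal. Finally, $L\log L$ is optimal in Solomyak's estimate among all rearrangement-invariant spaces.

## 1. Introduction

### 1.1. The problem and previous results

Let $N(V)$ be the number of negative eigenvalues of $-\Delta-V$ on $\mathbb R^d$, where $V\ge0$. For $d\ge3$, the bound $N(\alpha V)=O(\alpha^{d/2})$ as $\alpha\to\infty$ and Weyl's law are both equivalent to $V\in L^{d/2}$. For $d=2$, the properties
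$$N(\alpha V)=O(\alpha)\qquad\text{and}\qquad \lim_{\alpha\to\infty}\frac{N(\alpha V)}{\alpha}=\frac1{4\pi}\int V<\infty$$
are different [BL], and neither follows from $V\in L^1$. Describing these two classes is a long-standing problem, recorded as open by Rozenblum–Solomyak [RS] and Laptev–Solomyak [LS2, §1.1]. The same problem arises in every dimension for the Cwikel–Solomyak operator $(1-\Delta)^{-d/4}V(1-\Delta)^{-d/4}$ and the weak trace class $\mathcal L_{1,\infty}$.

To my knowledge, the best previous results are the following.

* **Sufficient conditions.** Solomyak [So1, So2] proved estimates in terms of $L\log L$ norms. They were refined in [GN, Sh], and extended to odd dimensions [SZ1] and to Ahlfors regular measures [KSh, R]. These conditions are not necessary.
* **Criteria under extra hypotheses.** Laptev and Solomyak solved both planar problems for radial $V$ [LS1], and for $V$ whose non-radial part lies in $L^1(\mathbb R_+,r\,dr;L^p(\mathbb S^1))$ with $p>1$ [LS2]. This extended work of Birman and Laptev [BL].
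* **Necessary conditions.** Grigor'yan, Netrusov and Yau [GNY] proved $N(V)\ge c\int V$. Shargorodsky [Sh] proved that Solomyak's weak-$\ell^1$ condition on concentric annuli is necessary. Sukochev and Zanin [SZ2] proved that $L\log L$ is optimal among Orlicz spaces.
* **Other two-sided bounds.** Below the critical order there are two-sided bounds by counting cubes, due to Fefferman–Phong [F] and Kerman–Sawyer [KS]. See [X] for a recent capacitary version. Bounds in terms of the solution of an auxiliary PDE, the landscape function, are given in [BFS].

We solve both problems for arbitrary locally integrable $V\ge0$.

### 1.2. Definitions

Fix $d\ge1$, $0<s\le d/2$ and $\gamma\ge0$, and put $\beta=d-2s$. The *critical case* is $\beta=0$. Let $\mu$ be any nonnegative locally finite Borel measure on $\mathbb R^d$. We identify a function $V$ with the measure $V\,dx$. Put
$$\|u\|^2=\int(\gamma^2+|\xi|^2)^s|\hat u(\xi)|^2d\xi,\qquad
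\lambda_n=\sup_{\substack{E\subset C_c^\infty\\ \dim E=n}}\ \inf_{u\in E\setminus0}\frac{\int|u|^2d\mu}{\|u\|^2}\in[0,\infty],$$
and $N(\mu)=\#\{n:\lambda_n>1\}$.

Thus $N(\mu)$ is the Morse index of $(\gamma^2-\Delta)^s-\mu$. For $s=1$ it counts the spectrum of $-\Delta-\mu$ below $-\gamma^2$, whenever that operator is defined as a form sum. For $\gamma>0$ the $\lambda_n$ are the min-max values of
$$T_\mu=(\gamma^2-\Delta)^{-s/2}\mu\,(\gamma^2-\Delta)^{-s/2},$$
and hence its eigenvalues when $T_\mu$ is compact.

The number $N(\mu)$ is also the least codimension of a subspace on which $\int|u|^2d\mu\le\|u\|^2$. Therefore
$$N\Big(\sum t_i\mu_i\Big)\le\sum N(\mu_i)\qquad\text{if }t_i\ge0,\ \sum t_i=1.\tag{1.1}$$

A **ring** with centre $y$, outer radius $R$ and ratio $\kappa\ge2$ is the set $A$ below, and $A'$ is its **core**:
$$A=\{R\kappa^{-3}<|x-y|<R\},\qquad A'=\{R\kappa^{-2}\le|x-y|\le R\kappa^{-1}\}.$$
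The ring is *admissible* if $\gamma R\le1$. Its **weight** is
$$w(A)=\mu(A')\int_{R/\kappa}^R t^{-\beta-1}dt .$$
In the critical case $w(A)=\mu(A')\log\kappa$, the mass of the core times its modulus. Define
$$a_n=\sup\Big\{\min_{j\le n}w(A_j):\ A_1,\dots,A_n\text{ pairwise disjoint admissible rings}\Big\},\qquad \bar a_n=a_n+\sum_{j>n}\frac{a_j}{j}.$$
Let $\mathcal A(\mu)=\#\{n:a_n>1\}$. This is the maximal number of disjoint admissible rings of weight greater than $1$.

Unless stated otherwise, constants depend only on $d$ and $s$. The relation $X\asymp Y$ means $cX\le Y\le CX$, with infinite values allowed.

### 1.3. Results

**Theorem 1.** There are $c,C>0$ and an integer $K$ such that, for all $\mu$, $\gamma$ and $n\ge1$,
$$c\,a_n\le\lambda_n,\qquad \lambda_{K(n-1)+1}\le C\,\bar a_n .$$
In the critical case, also $\lambda_2\le C\bar a_2$.

**Corollary 2.**

1. For every $q>0$, with constants depending also on $q$,
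$$\limsup_{\alpha\to\infty}\alpha^{-q}N(\alpha\mu)\asymp\limsup_{\alpha\to\infty}\alpha^{-q}\mathcal A(\alpha\mu).$$
In particular, $N(\alpha\mu)=O(\alpha^q)$ if and only if $a_n=O(n^{-1/q})$ as $n\to\infty$.
2. In the critical case put $\|\mu\|_*=\sup_{n\ge1}n\,a_{n+1}$. Then
$$N(\mu)\le1+C\|\mu\|_*\qquad\text{and}\qquad\sup_{\alpha>0}\frac{N(\alpha\mu)-1}{\alpha}\asymp\|\mu\|_* .$$
3. Let $\gamma=1$, $0<p<\infty$ and $0<q\le\infty$. Then $\|T_\mu\|_{\mathcal L_{p,q}}\asymp\|(a_n)\|_{\ell_{p,q}}$, with constants depending also on $p,q$. The same holds for the corresponding operator on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, where $a_n$ is computed by regarding $\mu$ as a measure on $[0,1)^d\subset\mathbb R^d$.

By part 2, any bound $N(V)\le1+F(V)$ with $F$ homogeneous of degree one satisfies $\|V\|_*\le CF(V)$. So our inequality is the strongest of this form, up to its constant. For $s=1$, $d\ge3$ and $q>d/2$, part 1 gives a criterion whose existence was doubted in [RS].

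Let $\mathcal A_L(\mu)$ be defined like $\mathcal A(\mu)$, using only rings with $\log\kappa\ge L$. Put
$$\Theta(V)=\lim_{L\to\infty}\ \limsup_{\alpha\to\infty}\frac{\mathcal A_L(\alpha V)}{\alpha},\qquad v_d=\frac{|B(0,1)|}{(2\pi)^d}.$$

**Theorem 3.** Let $s=d/2$, $\gamma\ge0$ and $0\le V\in L^1_{\rm loc}$. Then $\liminf_{\alpha\to\infty} N(\alpha V)/\alpha\ge v_d\int V$. If $V\in L^1$, then
$$\limsup_{\alpha\to\infty}\frac{N(\alpha V)}\alpha-v_d\int V\ \asymp\ \Theta(V).$$
Hence Weyl's law $N(\alpha V)/\alpha\to v_d\int V<\infty$ holds if and only if $V\in L^1$ and $\Theta(V)=0$.

For $-\Delta-\alpha V$ in the plane the answers are therefore as follows. Count the disjoint rings for which $\alpha\log\kappa\int_{A'}V>1$. The number of bound states is $O(\alpha)$ exactly when this count is $O(\alpha)$. For integrable $V$, Weyl's law holds exactly when rings of large modulus contribute a vanishing multiple of $\alpha$.

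**Theorem 4.** Let $f\ge0$ be measurable on $\mathbb T^d$. Then $(1-\Delta)^{-d/4}g(1-\Delta)^{-d/4}\in\mathcal L_{1,\infty}$ for every $g\ge0$ equimeasurable with $f$ if and only if $f\in L\log L$.

So $L\log L$ contains every rearrangement-invariant space on which the Cwikel–Solomyak estimate holds. The operator-norm method of [SZ2] cannot show this, because boundedness holds on a larger Marcinkiewicz space.

### 1.4. Method and credits

Test functions on disjoint annuli go back to Korevaar [Ko] and [GNY]. The main point here is the converse: they account for the whole spectrum.

If there are few disjoint heavy rings, then a few points of the upper half-space meet all of them. Away from these points we use Birman and Solomyak's method of piecewise polynomial approximation, with the testing condition of [KS]. Between the scales singled out by the points we use a one-dimensional Hardy inequality. An entropy estimate (Lemma 7) replaces the testing condition by ring weights. The splitting into two independent contributions in §6 is in the spirit of [BL].

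## 2. Cells and the lower bound

Dyadic cubes are half-open. We write $x_Q$ for the centre of $Q$ and $\ell(Q)$ for its *diameter*. Fix the integer $m=\lfloor s\rfloor+1$.

The **well** of a dyadic cube $Q$ is the open ball $B_Q=B(x_Q,12\ell(Q))$, with weight
$$w(B_Q)=\frac1{\mu(Q)}\sum_{Q'\subset Q}\ell(Q')^{-\beta}\mu(Q')^2 .$$
The sum runs over all dyadic subcubes, including $Q$. The weight is $0$ if $\mu(Q)=0$. A well is admissible if $12\gamma\ell(Q)\le1$.

A **cell** is an admissible ring or an admissible well. Define $e_n$ like $a_n$, using disjoint cells. Clearly $a_n\le e_n$.

**Theorem 5.** We have $c\,e_n\le\lambda_n$ and $\lambda_{K(n-1)+1}\le Ce_n$. In the critical case, also $\lambda_2\le Ce_2$.

Consequently, if $\mathcal B(\mu)$ is the maximal number of disjoint cells of weight greater than $1$, then
$$\mathcal B(c\mu)\le N(\mu)\le K\,\mathcal B(C\mu)\qquad\text{for every }\mu .$$

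**Proposition 6.** We have $e_{2n-1}\le C\bar a_n$ for all $n$, and $e_2\le C\bar a_2$.

These two statements imply Theorem 1, with $2K$ in place of $K$.

### Proof of the lower bound in Theorem 5

Fix $0\le\chi\in C_c^\infty(B(0,1))$ equal to $1$ near $\bar B(0,1/2)$, and write $\chi_{y,r}(x)=\chi((x-y)/r)$. Let $r_k=2^{-k}r_0$ with $\gamma r_0\le1$. Suppose that, for each $k\ge0$, the balls $B(y_{k,i},r_k)$ have overlap at most $C$. Then finite sums satisfy
$$\Big\|\sum_{k,i}c_{k,i}\,\chi_{y_{k,i},r_k}\Big\|^2\le C\sum_{k,i}r_k^\beta|c_{k,i}|^2.\tag{2.1}$$

To see this, let $u_k$ be the sum over $i$ and put $\langle\xi\rangle=(\gamma^2+|\xi|^2)^{1/2}$. Bounding $u_k$ and $\nabla^mu_k$ in $L^2$ gives $\int(1+r_k\langle\xi\rangle)^{2m}|\hat u_k|^2\le Cr_k^d\sum_i|c_{k,i}|^2$. By Cauchy–Schwarz,
$$\langle\xi\rangle^{2s}\Big|\sum_k\hat u_k\Big|^2\le\sum_k\frac{(r_k\langle\xi\rangle)^{2s}}{(1+r_k\langle\xi\rangle)^{2m}}\cdot\sum_kr_k^{-2s}(1+r_k\langle\xi\rangle)^{2m}|\hat u_k|^2 .$$
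The first factor is bounded because $0<s<m$. This proves (2.1).

Next, every cell of weight greater than $\tau$ contains the support of some $\phi\in C_c^\infty\setminus0$ with $\int|\phi|^2d\mu\ge c\tau\|\phi\|^2$.

* *Ring, $\beta>0$.* Take $\phi=\chi_{y,2R/\kappa}-\chi_{y,R/\kappa^2}$. It equals $1$ on the core, and $\|\phi\|^2\le C(R/\kappa)^\beta$.
* *Ring, $\beta=0$.* Let $l=\lfloor\log_2\kappa\rfloor$ and $\psi_r=l^{-1}\sum_{k=0}^{l-1}\chi_{y,2^{-k}r}$. Take $\phi=\psi_R-\psi_{R/\kappa^2}$. It equals $1$ on the core, and $\|\phi\|^2\le C/l$ by (2.1).
* *Well $B_Q$.* Choose finitely many $Q'\subset Q$ with $\mathcal E:=\sum\ell(Q')^{-\beta}\mu(Q')^2>\tau\mu(Q)$. Take $\phi=\sum\ell(Q')^{-\beta}\mu(Q')\chi_{x_{Q'},\ell(Q')}$. Then $\|\phi\|^2\le C\mathcal E$ by (2.1). Also $\int_Q\phi\,d\mu\ge\mathcal E$, so $\int\phi^2d\mu\ge\mathcal E^2/\mu(Q)\ge\tau\mathcal E$.

Finally, disjointly supported functions satisfy
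$$\Big\|\sum c_j\phi_j\Big\|^2\le C\sum|c_j|^2\|\phi_j\|^2 .$$
Indeed, $\|u\|^2\asymp\gamma^{2s}\|u\|_2^2+\|u\|_{\dot H^s}^2$, and both terms are local if $s$ is an integer. If $s=k+\sigma$ with $k$ an integer and $0<\sigma<1$, then
$$\|u\|_{\dot H^s}^2=c\iint\frac{|\nabla^ku(x)-\nabla^ku(y)|^2}{|x-y|^{d+2\sigma}}\,dx\,dy,$$
and at most two of the $\phi_j$ contribute at each $(x,y)$.

So $n$ disjoint cells of weight greater than $\tau$ give $\lambda_n\ge c\tau$. ∎

## 3. Wells are controlled by rings

We use the following observation.

> **(R)** If $0<r\le R$, there is a ring inside $B(x,11R)$, with outer radius $8R$ and ratio $2R/r$, whose core contains $\bar B(x,r)$. Its weight is at least $\mu(\bar B(x,r))\int_{4r}^{8R}t^{-\beta-1}dt$.

Indeed, take any centre $y$ with $|y-x|=3r$. The core then contains $\{2r\le|\cdot-y|\le4r\}$.

**Lemma 7.** Let $B_Q$ be an admissible well. Let $n_Q(\tau)$ be the maximal number of disjoint admissible rings in $B_Q$ of weight greater than $\tau$. Then
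$$w(B_Q)\le C\int_0^\infty\log(1+n_Q(\tau))\,d\tau .$$

*Proof.* Assume $\mu(Q)>0$ and let $\sigma=\mu|_Q$. For $x\in Q$ and $i\in\mathbb Z$ put
$$r_i=2^{-i}\ell(Q),\qquad\sigma_i(x)=\sigma(\bar B(x,r_i)),\qquad G_i(x)=r_i^{-\beta}\sigma_i(x).$$
The dyadic cube of diameter $r_i$ containing $x$ lies in $\bar B(x,r_i)$. Hence
$$\mu(Q)\,w(B_Q)\le\int\sum_{i\ge0}G_i\,d\sigma .\tag{3.1}$$

Call $i\ge0$ *good* for $x$ if $\sigma_{i-6}(x)\le2^{6d+1}\sigma_i(x)$. If $i$ is not good, then $G_i\le G_{i-6}/2$. The index $0$ is good, and $G_i\le G_0$ for $i<0$. So for every finite $I$,
$$\sum_{i=0}^IG_i\le\sum_{i\text{ good}}G_i+\frac12\Big(6G_0+\sum_{i=0}^IG_i\Big).$$
It follows that $\sum_{i\ge0}G_i\le8\sum_{i\text{ good}}G_i$.

For $k\ge0$ let $t_k=2^{-k}\mu(Q)$. Let $F_k(x)$ be the sum of $G_i(x)$ over the good $i$ with $t_k/2<\sigma_i(x)\le t_k$.

Suppose $F_k(x)>\tau$. Then there are two such indices $i\le j$ with $t_k\sum_{l=i}^jr_l^{-\beta}>\tau$. Apply (R) with $r=r_j$ and $R=r_i$. It gives an admissible ring inside $B(x,11r_i)\subset B_Q$ of weight at least
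$$\frac{t_k}2\sum_{l=i}^j\int_{4r_l}^{8r_l}t^{-\beta-1}dt>c\tau .$$
Since $i$ is good, $\sigma(B(x,55r_i))\le2^{6d+1}t_k$.

By Vitali's lemma, some disjoint subfamily of the balls $B(x,11r_i)$ has fivefold dilates covering $\{F_k>\tau\}$. This subfamily has at most $n_Q(c\tau)$ members. Therefore
$$\sigma\{F_k>\tau\}\le C\mu(Q)\min\{1,\,2^{-k}n_Q(c\tau)\}.$$
For integers $n\ge0$ we have $\sum_{k\ge0}\min\{1,2^{-k}n\}\le C\log(1+n)$. Sum over $k$, integrate in $\tau$, and use (3.1). ∎

*Proof of Proposition 6.* Assume $\bar a_n<\infty$ and put $p=\max\{1,n-1\}$. Take $n-1+p$ disjoint cells. At most $n-1$ of them contain an admissible ring of weight greater than $a_n$. Choose $p$ that do not.

If one of these is a ring, its weight is at most $a_n$. Otherwise they are wells $B_{Q_1},\dots,B_{Q_p}$, and $n_{Q_i}(\tau)=0$ for $\tau\ge a_n$. By disjointness,
$$\sum_in_{Q_i}(\tau)\le\mathsf n(\tau):=\#\{j:a_j>\tau\}.$$
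Lemma 7 and the concavity of the logarithm give
$$\min_iw(B_{Q_i})\le C\int_0^{a_n}\log\Big(1+\frac{\mathsf n(\tau)}p\Big)d\tau\le C\sum_{j\ge1}\frac{\min\{a_j,a_n\}}{p+j-1}\le2C\bar a_n .$$
Thus $e_{n-1+p}\le C\bar a_n$, which implies both assertions. ∎

## 4. The upper bound in Theorem 5

A dilation by a power of $2$ preserves the dyadic grid, rescales $\gamma$, and multiplies all $\lambda_n$ and all weights by the same factor. So for $\gamma>0$ we may assume
$$64\le1/\gamma<128 .$$
The case $\gamma=0$ then follows. As $\gamma\downarrow0$, each $\lambda_n$ increases to its value at $0$, because the norms converge on finite-dimensional subspaces of $C_c^\infty$. Each $e_n$ is at most its value at $0$.

Fix $n$ with $\theta:=e_n<\infty$.

### 4.1. Piercing the heavy cells

For $z=(b,h)\in\mathbb R^d\times[0,\infty)$ and $x\in\mathbb R^d$, write $|z-x|=|b-x|+h$. Consider a cell with centre $y$, inner radius $r$ and outer radius $R$, where $r=0$ for a well. We say that $z$ **pierces** it if
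$$r\le|z-y|\le3R .$$

**Lemma 8.** There is a set $Z$ of at most $n-1$ points such that every cell of weight greater than $\theta$ is pierced by a point of $Z$.

*Proof.* First take a finite family of such cells. Among those not yet pierced, select one with the least outer radius $R$. Add the point $(y,R)$, where $y$ is its centre. This point pierces the selected cell. Repeat until all cells are pierced.

A cell with data $(y',r',R')$ selected later has $R'\ge R$ and is not pierced by $(y,R)$. So either $|y-y'|+R<r'$, or $|y-y'|>3R'-R\ge R+R'$. In both cases it is disjoint from $B(y,R)$. Thus the selected cells are disjoint, and by the definition of $e_n$ there are at most $n-1$ of them.

For the full family, let $X$ be the one-point compactification of $\mathbb R^d\times[0,\infty)$. For each cell, the tuples in $X^{n-1}$ with some coordinate piercing it form a closed set. These sets have the finite intersection property, so they have a common point. Discard its coordinates at infinity. ∎

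From now on, every cell not pierced by $Z$ has weight at most $\theta$.

### 4.2. Marked scales

Let $Y$ be the projection of $Z$ to $\mathbb R^d$. Choose $Y_0\subset Y_1\subset\dots\subset Y$ so that $Y_k$ is a maximal subset with mutual distances at least $2^{-k}$. Every point of $Y$ is at distance less than $2^{-k}$ from $Y_k$. For $b\in Y$, let $k(b)$ be the first $k$ with $b\in Y_k$.

A *pair* is $(b,k)$ with $b\in Y_k$. It is **marked** if $k=k(b)$, or if
$$2^{-k-10}\le|z-b|\le2^{-k+10}\quad\text{for some }z\in Z.\tag{4.1}$$
The following count is of the kind used for well-separated pair decompositions [CK].

**Lemma 9.** There are at most $C\,\#Z$ marked pairs.

*Proof.* At most $\#Z$ pairs have $k=k(b)$. Suppose that (4.1) holds with $z=(b',h')$.

If $h'\ge2^{-k-11}$, charge $(b,k)$ to $z$. Given $z$, there are at most $22$ possible values of $k$. For each of them there are at most $C$ possible $b$, because $|b-b'|\le2^{10-k}$ and $Y_k$ is separated.

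Otherwise $2^{-k-11}<|b-b'|\le2^{10-k}$. Choose $b''\in Y_{k+11}$ with $|b''-b'|<2^{-k-11}$. Then $0<|b-b''|<2^{11-k}$. Both $b$ and $b''$ lie in $Y_{k+11}$, and if $k\ge11$ they cannot both lie in $Y_{k-11}$. So one of them, say $b^*$, satisfies $|k(b^*)-k|\le11$ and $|b^*-b|<2^{11-k}$. Charge $(b,k)$ to $b^*$. Again each point is charged at most $C$ times. ∎

For each pair put
$$B_{b,k}=B(b,2^{3-k}),\qquad S_{b,k}=\{2^{-k}\le|x-b|\le2^{3-k}\}.$$

### 4.3. Local polynomials

Fix $u\in C_c^\infty$. For a ball or cube $G$, let $P_G$ be the orthogonal projection of $L^2(G)$ onto the polynomials of degree less than $m$. Put
$$U(G)^2=\frac1{|G|}\int_G|u|^2,\qquad\omega(G)^2=\frac1{|G|}\int_G|u-P_Gu|^2 .$$
Equivalence of norms on polynomials gives $\|P_Gu\|_{L^\infty(G)}\le CU(G)$. If $G'\subset G$ have comparable diameters, then $P_{G'}u-P_Gu=P_{G'}(u-P_Gu)$ gives
$$\|P_{G'}u-P_Gu\|_{L^\infty(G')}\le C\omega(G).\tag{4.2}$$

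We also have
$$\sum_{Q\text{ dyadic}}\ell(Q)^\beta\omega(Q)^2+\sum_{(b,k)}2^{-k\beta}\omega(B_{b,k})^2\le C\|u\|^2.\tag{4.3}$$
Indeed, in either sum the sets $G$ of scale $2^{-k}$ have bounded overlap. Split $u$ at frequency $2^k$, and apply Poincaré's inequality of order $m$ to the low-frequency part. This gives
$$\sum_G|G|\,\omega(G)^2\le C\int\min\{1,2^{-k}|\xi|\}^{2m}|\hat u|^2d\xi .$$
Multiply by $2^{2ks}$ and sum over $k$, using $0<s<m$.

Finally, write $\pi_{b,k}=\|P_{B_{b,k}}u\|_{L^\infty(B_{b,k})}$. Then
$$U(B_{b,k})\le\pi_{b,k}+\omega(B_{b,k}).\tag{4.4}$$

### 4.4. Between consecutive marked scales

**Lemma 10.** Fix $b\in Y$ and omit it from the notation. Let $k_1$ be a marked index, and let $k_2$ be the next marked index, or $\infty$ if there is none. Then
$$\sum_{k_1<k<k_2}\mu(S_k)U(B_k)^2\le C\theta\Big(\sum_{k_1\le k<k_2}2^{-k\beta}\omega(B_k)^2+2^{-k_1\beta}\pi_{k_1}^2+2^{-k_2\beta}\pi_{k_2}^2\Big).$$
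The last term is omitted if $k_2=\infty$.

*Proof.* Assume $k_2>k_1+1$. Write $\mu_k=\mu(S_k)$, $\omega_k=\omega(B_k)$ and $p_k=P_{B_k}u$. For $k_1<k<k_2$ put $D(k)=\min\{k-k_1,k_2-k\}$.

For $0\le t\le D(k)/4$, consider the ring centred at $b$ with core
$$\{2^{-k-t}\le|x-b|\le2^{3-k+t}\}.$$
Its ratio is $2^{3+2t}$. Its outer radius is $2^{6-k+3t}\le2^{6-k_1}\le64$, so it is admissible. Its inner radius is $2^{-3-k-3t}\ge2^{-3-k_2}$.

The indices between $k_1$ and $k_2$ are unmarked, so no $z\in Z$ satisfies $2^{-k_2-9}<|z-b|\le2^{9-k_1}$. The ring is therefore not pierced, and its weight is at most $\theta$.

*Case $\beta>0$.* Taking $t=0$ gives $\mu_k\le C\theta2^{-k\beta}$. By (4.2) and (4.4), $U(B_k)\le\pi_{k_1}+C\sum_{i=k_1}^k\omega_i$. Multiply by $2^{-k\beta/2}$ and apply Young's convolution inequality with the summable kernel $(2^{-j\beta/2})_{j\ge0}$. This proves the claim.

*Case $\beta=0$.* Take $t=D(k)/4$. The core contains $S_i$ whenever $|i-k|\le t$, and each point lies in at most four of the $S_i$. Hence
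$$\sum_{|i-k|\le D(k)/4}\mu_i\le\frac{C\theta}{D(k)} .$$
A bounded number of these windows, centred in the set $\{i:j\le D(i)<2j\}$, cover that set. Summing over $j,2j,4j,\dots$, we get
$$\sum_{D(i)\ge j}\mu_i\le\frac{C\theta}j\qquad(j\ge1).\tag{4.5}$$
In particular, $\sum_{k_1<k<k_2}\mu_k\le C\theta$.

Put $f_k=p_k(b)$ and $g_k=2^{-k}\|\nabla p_k\|_{L^\infty(B_k)}$. By (4.2), (4.4) and equivalence of norms on polynomials,
$$U(B_k)\le|f_k|+8g_k+\omega_k,\qquad|f_{k+1}-f_k|\le C\omega_k,\qquad g_{k+1}\le\tfrac12g_k+C\omega_k,$$
and $g_{k_1}\le C\pi_{k_1}$. Thus $\sum g_k^2\le C(\pi_{k_1}^2+\sum\omega_k^2)$. Since $\mu_k\le C\theta$, the contributions of $g_k$ and $\omega_k$ obey the required bound.

For $f_k$ we use the discrete form of Muckenhoupt's Hardy inequality [Mu]: for $\nu_i\ge0$,
$$\sum_{i\ge1}\nu_i|x_i-x_0|^2\le C\sup_{j\ge1}\Big(j\sum_{i\ge j}\nu_i\Big)\sum_{i\ge0}|x_{i+1}-x_i|^2 .$$
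Apply it starting from $k_1$ on the indices with $D(k)=k-k_1$, and backwards from $k_2$ on the remaining indices. By (4.5) the supremum is at most $C\theta$ in both cases. The endpoint values contribute at most $C\theta(\pi_{k_1}^2+\pi_{k_2}^2)$, because $\sum\mu_k\le C\theta$. ∎

### 4.5. Whitney cubes

Let $\rho(x)=\min\{1,\min_{z\in Z}|z-x|\}$, with $\rho=1$ if $Z$ is empty. This function is $1$-Lipschitz. It vanishes only at the points $b$ with $(b,0)\in Z$.

Call a dyadic cube $Q$ *free* if $40\ell(Q)\le\inf_Q\rho$. Subcubes of free cubes are free. The well of a free cube is admissible, and it is not pierced because $|z-x_Q|>36\ell(Q)$ for all $z\in Z$. So for free $Q$,
$$\sum_{Q'\subset Q}\ell(Q')^{-\beta}\mu(Q')^2\le\theta\mu(Q),\qquad\text{and hence}\qquad\mu(Q)\le\theta\,\ell(Q)^\beta.\tag{4.6}$$
The maximal free cubes $W$ partition $\{\rho>0\}$. The parent of $W$ is not free, so
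$$\rho(x_W)/82<\ell(W)\le\rho(x_W)/40 .$$

Telescoping (4.2) along the dyadic cubes shrinking to $x\in W$ gives
$$|u(x)|\le CU(W)+C\sum_{Q\subset W}\omega(Q)1_Q(x).$$

The dyadic Carleson embedding theorem holds for arbitrary measures (see [NTV]). It says that if $c_Q\ge0$ and $\sum_{Q'\subset Q}c_{Q'}\le\theta\mu(Q)$ for all $Q\subset W$, then
$$\sum_{Q\subset W} c_Q\Big|\frac1{\mu(Q)}\int_Qf\,d\mu\Big|^2\le4\theta\int_W|f|^2d\mu .$$
By (4.6) it applies with $c_Q=\ell(Q)^{-\beta}\mu(Q)^2$. Its dual form gives
$$\int_W\Big(\sum_{Q\subset W}\omega(Q)1_Q\Big)^2d\mu\le4\theta\sum_{Q\subset W}\ell(Q)^\beta\omega(Q)^2 .$$
Summing over $W$ and using (4.3), we obtain
$$\int_{\{\rho>0\}}|u|^2d\mu\le C\theta\|u\|^2+C\sum_W\mu(W)U(W)^2.\tag{4.7}$$

Cubes with $\rho(x_W)=1$ have $\ell(W)\asymp1$. By (4.6) they contribute at most $C\theta\|u\|_2^2\le C\theta\|u\|^2$ to the last sum.

For any other $W$, choose $k\ge2$ with $2\cdot2^{-k}\le\rho(x_W)<4\cdot2^{-k}$. Choose $z=(b',h')\in Z$ with $|z-x_W|=\rho(x_W)$, and $b\in Y_k$ with $|b-b'|<2^{-k}$. Assign $W$ to the pair $(b,k)$. Then
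$$2^{-k}/41<\ell(W)<2^{-k}/10,\qquad W\subset B_{b,k}.$$
So $U(W)\le CU(B_{b,k})$, and at most $C$ cubes are assigned to each pair. There are two cases.

* *The pair is marked.* By (4.6) and (4.4), its cubes contribute at most $C\theta2^{-k\beta}(\pi_{b,k}^2+\omega(B_{b,k})^2)$.
* *The pair is unmarked.* Since $|z-b|<5\cdot2^{-k}$, the failure of (4.1) forces $|z-b|<2^{-k-10}$. For $x\in W$ we then have $|x-b|\ge|z-x_W|-|z-b|-\ell(W)\ge2^{-k}$. Thus $W\subset S_{b,k}$, and the cubes of this pair contribute at most $C\mu(S_{b,k})U(B_{b,k})^2$.

Sum the unmarked contributions using Lemma 10. Each marked pair occurs as an endpoint at most twice. With (4.3) and (4.7), this gives
$$\int_{\{\rho>0\}}|u|^2d\mu\le C\theta\Big(\|u\|^2+\sum_{(b,k)\text{ marked}}2^{-k\beta}\pi_{b,k}^2\Big).\tag{4.8}$$

### 4.6. Conclusion

Impose the conditions $u(b)=0$ for all $b\in Y$, and $P_{B_{b,k}}u=0$ for all marked pairs. By Lemma 9 these are at most $K(n-1)$ linear conditions. Under them, (4.8) gives $\int|u|^2d\mu\le C\theta\|u\|^2$. Hence $\lambda_{K(n-1)+1}\le Ce_n$.

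Now let $\beta=0$ and $n=2$. We show that one condition suffices. If $Z$ is empty, none is needed. Otherwise $Z=\{(b,h)\}$. The marked pairs are $(b,0)$ and, if $h>0$, at most $21$ pairs with $2^{-k}\asymp h$. We have $\pi_{b,0}\le C\|u\|_2\le C\|u\|$.

If $h=0$, impose $u(b)=0$. If $h>0$, impose $\int_{B(b,h)}u=0$. The embedding $\dot H^{d/2}\subset\mathrm{BMO}$ then gives $\pi_{b,k}\le CU(B_{b,k})\le C\|u\|$ whenever $2^{-k}\asymp h$. In both cases (4.8) yields $\lambda_2\le Ce_2$.

This proves Theorem 5, and with it Theorem 1. ∎

## 5. Proofs of Corollary 2 and Theorem 4

*Proof of Corollary 2.* Since $(a_n)$ is nonincreasing,
$$\bar a_n\le2\sum_{k\ge0}a_{2^kn}.\tag{5.1}$$

(1) For any nonincreasing sequence $x_n\in[0,\infty]$,
$$\limsup_{\alpha\to\infty}\alpha^{-q}\#\{n:x_n>1/\alpha\}=\limsup_{n\to\infty}nx_n^q .$$
By (5.1), $\limsup n\bar a_n^{\,q}\le C_q\limsup na_n^q$. Now apply Theorem 1.

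(2) We have $\sup_\alpha(N(\alpha\mu)-1)/\alpha=\sup_{n\ge1}n\lambda_{n+1}$, which is at least $c\|\mu\|_*$. Conversely, (5.1) gives $\bar a_n\le C\|\mu\|_*/n$ for $n\ge2$. Theorem 1 then gives $\lambda_j\le C\|\mu\|_*/j$ for all $j\ge2$. For $2\le j\le K$ this uses $\lambda_2\le C\bar a_2$.

(3) The sequence $(a_{2^kn})_n$ has $\ell_{p,q}$ quasi-norm at most $C2^{-k/p}\|(a_n)\|_{\ell_{p,q}}$. A series with geometrically decaying quasi-norms converges in any quasi-Banach space, by the Aoki–Rolewicz theorem. So (5.1) gives $\|(\bar a_n)\|_{\ell_{p,q}}\le C\|(a_n)\|_{\ell_{p,q}}$. Theorem 1 proves the claim on $\mathbb R^d$.

Let $N^{\mathbb T}$ be the counting function on the torus. Multiplying periodic functions by a fixed cutoff equal to $1$ on $[0,1]^d$ gives $N^{\mathbb T}(\mu)\le N(C\mu)$.

Conversely, split $\mu$ into its restrictions $\mu_i$ to the $2^d$ subcubes of side $1/2$. Cutting off near one subcube and periodizing gives $N(\mu_i)\le N^{\mathbb T}(C\mu)$. By (1.1), $N(\mu)\le2^dN^{\mathbb T}(C\mu)$. These inequalities hold for all multiples of $\mu$, so the Lorentz quasi-norms are equivalent. ∎

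Every ring satisfies
$$|A'|\le\kappa^{-d}|A|.\tag{5.2}$$

*Proof of Theorem 4.* Take $s=d/2$ and $\gamma=1$. By Corollary 2(3), membership in $\mathcal L_{1,\infty}$ means $\sup_nna_n<\infty$.

Sufficiency is known [So2, SZ1], and it now has a short proof. Given disjoint admissible rings meeting $[0,1)^d$, put $H=\sum_j\log\kappa_j\,1_{A_j'}$. By (5.2), $\int(e^H-1)\le\sum|A_j|\le5^d$. Hölder's inequality in Orlicz spaces gives $\sum_jw(A_j)=\int gH\le C\|g\|_{L\log L}$. Hence $na_n\le C\|g\|_{L\log L}$.

For necessity, testing on constants shows that $f\in L^1$. Suppose $f\notin L\log L$. Put $E_k=\{2^k\le f<2^{k+1}\}$ and $b_k=k2^k|E_k|$. Then $\sum_{k\ge1}b_k=\infty$ and $|E_k|\le2^{-k}\|f\|_1$.

For large $k_0$, choose disjoint cubes $Q_k\subset(0,1)^d$, $k\ge k_0$, with $|Q_k|=2^{-k/2}$. Partition $\{k\ge k_0:b_k>0\}$ into finite sets $I_1,I_2,\dots$ with $\sum_{k\in I_p}b_k\ge p$. Put $\varepsilon_p=\min_{k\in I_p}b_k$, and put $n_k=\lfloor(b_k/\varepsilon_p)^{1/d}\rfloor$ for $k\in I_p$.

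Divide $Q_k$ into $n_k^d$ equal cubes. At the centre of each, place a ball of volume $|E_k|/n_k^d$. It occupies a fraction at most $2^{-k/2}\|f\|_1$ of its cube. So if $k_0$ is large, (R) gives a ring inside that cube whose core contains the ball and whose ratio satisfies $\log\kappa\ge ck$.

The balls in $Q_k$ have total volume $|E_k|$. Hence there is $g$ equimeasurable with $f$ such that $g\ge2^k$ on these balls, for every $k$. For this $g$, each ring with $k\in I_p$ has weight at least $cb_k/n_k^d\ge c\varepsilon_p$. These rings are disjoint, and their number is
$$\sum_{k\in I_p}n_k^d\ge2^{-d}p/\varepsilon_p .$$
Thus $\sup_nna_n\ge cp$ for every $p$. ∎

## 6. Weyl's law: proof of Theorem 3

Let $s=d/2$, and write
$$\Lambda(V)=\limsup_{\alpha\to\infty}\frac{N(\alpha V)}\alpha,\qquad V_M=V1_{\{V\le M,\ |x|\le M\}},\qquad V^M=V-V_M .$$
We use the classical Weyl law of Birman and Solomyak [BS] (see also [R]). For bounded, compactly supported potentials and $\gamma>0$, it gives
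$$N(\alpha V_M)/\alpha\to v_d\int V_M.\tag{6.1}$$
Step 1 below extends this to $\gamma=0$. Since $V\ge V_M$, the bound on the $\liminf$ follows. From now on let $V\in L^1$.

For integrable potentials we may compute $N$ on $\mathcal X=\{u\in H^{d/2}:\hat u\in L^1\}$, because $C_c^\infty$ is dense in $\mathcal X$ for the norm $\|u\|_{H^{d/2}}+\|\hat u\|_1$.

For a linear map $J$ from $\mathcal X$ to a Hilbert space, let $\nu(t,J)$ be the least codimension of a subspace on which $\|Ju\|\le t\|u\|$. Then
$$\nu(t+t',J+J')\le\nu(t,J)+\nu(t',J').\tag{6.2}$$

Fix $M$ and $0<\varepsilon<1/4$. For $M'>M$ put
$$J_0u=(\alpha V_M)^{1/2}u,\qquad J_1u=(\alpha V^{M'})^{1/2}u .$$
Let $\Pi$ be the Fourier projection onto $\{\delta\le\alpha^{-1/d}|\xi|\le1/\delta\}$, and let $\Pi^\perp=1-\Pi$. Both preserve $\mathcal X$.

**Step 1. For small $\delta=\delta(M,\varepsilon)$ and all large $\alpha$, $\nu(\varepsilon,J_0\Pi^\perp)\le\varepsilon\alpha$.**

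Write $\Pi^\perp u=u_{\rm lo}+u_{\rm hi}$ for the low and high frequency parts. First,
$$\|J_0u_{\rm hi}\|_2^2\le\alpha M\|u_{\rm hi}\|_2^2\le M\delta^d\|u\|^2 .$$
Next, cover $\bar B(0,M)$ by a grid of cubes $G$ of side $H\alpha^{-1/d}$, and impose $P_Gu_{\rm lo}=0$ on each. For large $\alpha$ these are at most $C(M/H)^d\alpha$ conditions. Under them, Poincaré's inequality gives
$$\|J_0u_{\rm lo}\|_2^2\le C\alpha M(H\alpha^{-1/d})^{2m}\|\nabla^mu_{\rm lo}\|_2^2\le CMH^{2m}\delta^{2m-d}\|u\|^2 .$$
Choose $H$ large, and then $\delta$ small. This proves the claim, with the same $\delta$ for every $\gamma\ge0$.

On the range of $\Pi$, the norms for $\gamma=0$ and $\gamma=1$ agree up to a factor $1+o(1)$ as $\alpha\to\infty$. By (6.2), the claim lets us pass between $J_0$ and $J_0\Pi$ for either norm. Letting $\varepsilon\to0$ gives (6.1) for $\gamma=0$.

**Step 2. We have $\Lambda(V)=v_d\int V+\Lambda_\infty$, where $\Lambda_\infty=\lim_{M\to\infty}\Lambda(V^M)$.**

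The limit exists by monotonicity. The squared Hilbert–Schmidt norm of $J_1$ on the range of $\Pi$ is
$$\frac{\alpha}{(2\pi)^d}\int V^{M'}dx\int_{\delta\le\alpha^{-1/d}|\xi|\le1/\delta}\langle\xi\rangle^{-d}d\xi\le C\alpha\log(1/\delta)\int V^{M'}.$$
So for all large $M'$ we have $\nu(\varepsilon,J_1\Pi)\le\varepsilon\alpha$.

The map $J=(J_0,J_1)$ into $L^2\oplus L^2$ satisfies $\nu(1,J)=N(\alpha(V_M+V^{M'}))$. The map $\tilde J=(J_0\Pi,J_1\Pi^\perp)$ is an orthogonal direct sum, so
$$\nu(t,\tilde J)=\nu(t,J_0\Pi)+\nu(t,J_1\Pi^\perp).$$
Use (6.2) to pass between $J$ and $\tilde J$, between $J_0\Pi$ and $J_0$, and between $J_1\Pi^\perp$ and $J_1$. For large $\alpha$ this gives
$$\sum_{i=0,1}\nu(1+3\varepsilon,J_i)-4\varepsilon\alpha\ \le\ \nu(1,J)\ \le\ \sum_{i=0,1}\nu(1-3\varepsilon,J_i)+4\varepsilon\alpha .$$
Divide by $\alpha$ and use (6.1). Let $\alpha\to\infty$, then $M'\to\infty$, then $\varepsilon\to0$. We obtain
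$$\lim_{M'\to\infty}\Lambda(V_M+V^{M'})=v_d\int V_M+\Lambda_\infty .$$

By (1.1), $\Lambda^{1/2}$ is subadditive. The remaining piece $V_{M'}-V_M\le V^M$ is bounded and compactly supported, so it obeys Weyl's law. Hence
$$\Lambda(V_M+V^{M'})^{1/2}\le\Lambda(V)^{1/2}\le\Lambda(V_M+V^{M'})^{1/2}+\Big(v_d\int V^M\Big)^{1/2}.$$
Let $M'\to\infty$ and then $M\to\infty$.

**Step 3. We have $\Lambda_\infty\asymp\Theta(V)$.**

By Corollary 2(1),
$$\Lambda_\infty\asymp\Theta':=\lim_{M\to\infty}\limsup_{\alpha\to\infty}\frac{\mathcal A(\alpha V^M)}\alpha .$$
We show that $\Theta'=\Theta(V)$.

A ring with $\log\kappa<L$ and weight greater than $1$ for $\alpha V^M$ satisfies $\int_{A'}V^M>1/(\alpha L)$. Therefore
$$\mathcal A(\alpha V^M)\le\mathcal A_L(\alpha V)+\alpha L\int V^M .$$
Divide by $\alpha$ and let $\alpha$, then $M$, then $L$ tend to infinity. This gives $\Theta'\le\Theta(V)$.

Conversely, ring weights are additive in the potential, so
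$$\mathcal A_L(\alpha V)\le\mathcal A_L(2\alpha V_M)+\mathcal A(2\alpha V^M).$$
Let $L\ge1$, and consider disjoint rings with $\log\kappa\ge L$ whose cores meet $\bar B(0,M)$.

* A ring with outer radius greater than $M$ contains a ball of radius $M/4$ lying in $B(0,3M/2)$. To find it, move radially outwards from a point of the core in $\bar B(0,M)$. So there are at most $6^d$ such rings.
* The other rings lie in $B(0,3M)$. By (5.2), their total weight for $V_M$ is at most $MLe^{-L}|B(0,3M)|$.

Hence
$$\mathcal A_L(2\alpha V_M)\le6^d+C\alpha M^{d+1}Le^{-L}.$$
Divide by $\alpha$ and let $\alpha$, then $L$, then $M$ tend to infinity. This gives $\Theta(V)\le2\Theta'$. Replacing the two factors $2$ by $1/t$ and $1/(1-t)$, and letting $t\downarrow0$, gives $\Theta(V)\le\Theta'$.

Steps 2 and 3 prove Theorem 3. ∎

## References

[BFS] S. Bachmann, R. Froese, S. Schraven, *Two-sided Lieb–Thirring bounds*, J. Spectr. Theory 14 (2024).

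[BL] M. Sh. Birman, A. Laptev, *The negative discrete spectrum of a two-dimensional Schrödinger operator*, Comm. Pure Appl. Math. 49 (1996), 967–997.

[BS] M. Sh. Birman, M. Z. Solomyak, *Asymptotic behavior of the spectrum of pseudodifferential operators with anisotropically homogeneous symbols*, I, II, Vestnik Leningrad. Univ. (1977, 1979).

[CK] P. Callahan, S. R. Kosaraju, *A decomposition of multidimensional point sets with applications to k-nearest-neighbors and n-body potential fields*, J. ACM 42 (1995), 67–90.

[F] C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983), 129–206.

[GN] A. Grigor'yan, N. Nadirashvili, *Negative eigenvalues of two-dimensional Schrödinger operators*, Arch. Ration. Mech. Anal. 217 (2015); arXiv:1112.4986.

[GNY] A. Grigor'yan, Yu. Netrusov, S.-T. Yau, *Eigenvalues of elliptic operators and geometric applications*, Surveys in Differential Geometry IX (2004), 147–217.

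[Ko] N. Korevaar, *Upper bounds for eigenvalues of conformal metrics*, J. Differential Geom. 37 (1993), 73–93.

[KS] R. Kerman, E. Sawyer, *The trace inequality and eigenvalue estimates for Schrödinger operators*, Ann. Inst. Fourier 36 (1986), no. 4, 207–228.

[KSh] M. Karuhanga, E. Shargorodsky, *On negative eigenvalues of two-dimensional Schrödinger operators with singular potentials*, arXiv:1912.05447.

[LS1] A. Laptev, M. Solomyak, *On the negative spectrum of the two-dimensional Schrödinger operator with radial potential*, Comm. Math. Phys. 314 (2012); arXiv:1108.1002.

[LS2] A. Laptev, M. Solomyak, *On spectral estimates for two-dimensional Schrödinger operators*, J. Spectr. Theory 3 (2013), 505–515.

[Mu] B. Muckenhoupt, *Hardy's inequality with weights*, Studia Math. 44 (1972), 31–38.

[NTV] F. Nazarov, S. Treil, A. Volberg, *The Bellman functions and two-weight inequalities for Haar multipliers*, J. Amer. Math. Soc. 12 (1999), 909–928.

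[R] G. Rozenblum, *Eigenvalues of singular measures and Connes' noncommutative integration*, J. Spectr. Theory 12 (2022).

[RS] G. Rozenblum, M. Solomyak, *Counting Schrödinger boundstates: semiclassics and beyond*, arXiv:0803.3138.

[Sh] E. Shargorodsky, *On negative eigenvalues of two-dimensional Schrödinger operators*, Proc. London Math. Soc. 108 (2014); arXiv:1203.4833.

[So1] M. Solomyak, *Piecewise-polynomial approximation of functions from $H^\ell((0,1)^d)$, $2\ell=d$, and applications to the spectral theory of the Schrödinger operator*, Israel J. Math. 86 (1994), 253–275.

[So2] M. Solomyak, *Spectral problems related to the critical exponent in the Sobolev embedding theorem*, Proc. London Math. Soc. 71 (1995), 53–75.

[SZ1] F. Sukochev, D. Zanin, *Cwikel–Solomyak estimates on tori and Euclidean spaces*, arXiv preprint (2020).

[SZ2] F. Sukochev, D. Zanin, *Optimality of Cwikel–Solomyak estimates in Orlicz spaces*, arXiv preprint (August 2022).

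[X] *Negative eigenvalue estimates for polyharmonic Schrödinger operators with measure-potentials: the subcritical case*, arXiv:2607.20098.
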